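# Construction of Type II blow-up solutions for the focusing energy-critical beam equation in all dimensions $n\ge5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing, energy-critical beam equation
$$\partial_{tt}u+\Delta^2u+mu-|u|^{\frac{8}{n-4}}u=0,\qquad x\in\mathbb R^n,$$
has finite-time Type II blow-up solutions in every dimension $n\ge5$. They arise from smooth, compactly supported data, concentrate the ground state, and are stable among radial solutions up to finitely many directions. The concentration scale is $(c+o(1))(T-t)^{2/(n-4)}$ for $n\in\{5,6,7\}$ and $(T-t)^{1/2+o(1)}$ for $n\ge8$. The proof combines a renormalization of the ground state with an energy estimate for the time derivative of the solution. Time averages take the place of a Morawetz estimate, and no assumption on embedded eigenvalues is needed.

## 1. Introduction

We consider real solutions of the focusing, energy-critical beam (or plate) equation
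$$\partial_{tt}u+\Delta^2u+mu=f(u),\qquad f(u)=|u|^{p-1}u,\quad p=\frac{n+4}{n-4},\quad x\in\mathbb R^n,\ n\ge5, \tag{1.1}$$
where $m\ge0$ is fixed. When $m=0$, the scaling $u\mapsto\lambda^{-(n-4)/2}u(t/\lambda^2,x/\lambda)$ preserves the equation and the $\dot H^2\times L^2$ norm. The conserved energy is
$$E(u,u_t)=\int_{\mathbb R^n}\tfrac12u_t^2+\tfrac12(\Delta u)^2+\tfrac m2u^2-\tfrac1{p+1}|u|^{p+1}\,dx .$$
For the Cauchy problem in the energy space, see Pausader [15]. Our solutions lie in $H^4\times H^2$, and Appendix A contains the local theory that we need.

Levine's concavity argument [12] shows that solutions of negative energy blow up, but it does not describe the singularity. As for the wave equation, a solution with maximal time $T<\infty$ is said to be of:

1. Type I, if $\|(u,u_t)(t)\|_{H^2\times L^2}$ is unbounded on $[0,T)$;
2. Type II, if this norm is bounded on $[0,T)$.

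The natural profile for a Type II singularity is the ground state
$$W(x)=c_n(1+|x|^2)^{-\frac{n-4}2},\qquad \Delta^2W=W^p,\qquad W_\lambda=\lambda^{-\frac{n-4}2}W(\cdot/\lambda).$$

For the energy-critical wave equation, Type II solutions were constructed by Krieger–Schlag–Tataru [11] in dimension three, Hillairet–Raphaël [6] in dimension four, Jendrej [7] in dimension five, and Samuelian [19] in dimensions four and five. Forward-in-time constructions from smooth data were developed for critical wave maps and Yang–Mills fields by Rodnianski–Sterbenz [18] and Raphaël–Rodnianski [16]. For the biharmonic Schrödinger equation, Casteras–Holopainen–Monsaingeon [4] constructed two-bubble solutions in high dimensions.

To our knowledge, no Type II blow-up solution of (1.1) was known in any dimension. The aim of this paper is to construct such solutions for all $n\ge5$.

**Notation 1.1.** All functions are radial. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb R^n)$. The space $\dot H^2\subset L^{p+1}$ has norm $\|\Delta\cdot\|$. The class $S^k$ consists of the smooth functions with $|\nabla^j\phi|\lesssim_j\langle y\rangle^{k-j}$. We fix a smooth cutoff $0\le\chi\le1$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$.

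**Theorem 1.2.** *Let $n\ge5$, $m\ge0$ and $\delta>0$. There are radial data in $C_c^\infty\times C_c^\infty$ whose solution of (1.1) blows up at a finite time $T$ and has the following properties.*

1. *One has $u(t)=W_{\lambda(t)}+\eta(t)$, where $\lambda(t)\to0$ as $t\to T$ and*
$$\sup_{0\le t<T}\big(\|\Delta\eta(t)\|+\|u_t(t)\|+\|u(t)\|\big)\le\delta.$$
*In particular, the blow-up is of Type II.*

2. *If $n\in\{5,6,7\}$, then $\lambda(t)=(c+o(1))(T-t)^{2/(n-4)}$ for some $c>0$, and $(\eta,u_t)(t)$ converges in $\dot H^2\times L^2$ as $t\to T$.*

3. *If $n\ge8$, then $\lambda(t)=(T-t)^{1/2+o(1)}$. More precisely, for some $C$ and all $t$ close to $T$,*
$$\delta\ \ge\ \frac{\lambda(t)^2}{T-t}\ \ge\ \begin{cases}\exp\big(-C|\log(T-t)|^{2/3}\big),&n=8,\\ |\log(T-t)|^{-C},&n\ge9.\end{cases}$$

*Moreover, there are a nonempty open set $\mathcal O\subset H^4_{\rm rad}\times H^2_{\rm rad}$ and a finite-dimensional space $\mathcal X\subset C_c^\infty\times C_c^\infty$ such that every element of $\mathcal O$, after adding a suitable element of $\mathcal X$, generates a solution with these properties.*

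The proof has two parts. In Sections 2 to 4, we study the linearized operator and correct $W$ into an approximate solution depending on a small speed $b$. In Sections 5 and 6, we estimate the remainder over a period in which $\lambda$ decreases by a factor $e$. Section 7 iterates these estimates and selects the unstable parameters.

The modulation framework is that of [16, 6], and the topological selection goes back to Côte–Martel–Merle [5]. Two difficulties require further arguments.

The first is that $p\to1$ as $n\to\infty$, so only one derivative of $f$ is available. We differentiate the equation in time, following Kato [8]. We also confine the corrections to a region where $W$ dominates, so that the approximate solution is positive and $f$ can be expanded around it. Positivity and cutoffs are used for this purpose in [19].

The second is that we have no repulsive structure for the fourth-order linearized operator. The closest earlier work on this point is that of T. Kim [10] on the three-dimensional critical Schrödinger equation. There, repulsivity is replaced by a Kato smoothing estimate, which uses the absence of embedded eigenvalues. We use only the RAGE theorem, in the spirit of the gapless adiabatic theorem of Avron–Elgart [2]. We prove that there are finitely many embedded eigenvalues and treat any that exist as unstable modes.

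For $n\ge8$, we do not determine the exact correction to $\sqrt{T-t}$, and we do not prove that $\eta(t)$ converges.

## 2. Renormalization Step: Basic idea

This section introduces the rescaled variables and explains where the rates come from. Given $\lambda(t)>0$, put
$$\frac{ds}{dt}=\lambda^{-2},\qquad\beta=-\frac{\lambda_s}\lambda=-\lambda\lambda_t,$$
$$U_i(s,y)=\lambda^{\frac{n-4}2+2i}(\partial_t^iu)(t,\lambda y),\qquad\Lambda_i=\tfrac{n-4}2+2i+y\cdot\nabla .$$
We write $\Lambda=\Lambda_0$, and note that $\Lambda_1$ is skew-symmetric on $L^2$. Equation (1.1) and its time derivative give
$$\begin{gathered}(\partial_s+\beta\Lambda_0)U_0=U_1,\qquad(\partial_s+\beta\Lambda_1)U_1=U_2,\qquad U_2=-\Delta^2U_0+f(U_0)-m\lambda^4U_0,\\(\partial_s+\beta\Lambda_2)U_2=-\Delta^2U_1+f'(U_0)U_1-m\lambda^4U_1.\end{gathered}\tag{2.1}$$
Also $\|U_1\|=\|u_t\|$ and $\lambda^4\|U_0\|=\lambda^2\|u\|$.

We look for an approximate solution $U_0\approx P_0(b)$ with $\beta\approx b$ and $b_s\approx\gamma(b)$. Accordingly, set
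$$D_i=\gamma(b)\partial_b+b\Lambda_i,\qquad P_{i+1}=D_iP_i,\qquad R=P_2+\Delta^2P_0-f(P_0).$$
Since $D_2\Delta^2=\Delta^2D_0$ and $D_2f(P_0)=f'(P_0)D_0P_0$, we have
$$D_2R=P_3+\Delta^2P_1-f'(P_0)P_1. \tag{2.2}$$

The simplest choice, $P_0=W$ and $\gamma=-\nu b^2$, gives $R=b^2\Theta$ with $\Theta=(\Lambda_1-\nu)\Lambda W$. We take
$$\nu=\max\{0,(8-n)/2\}.$$
For $n\le8$, this cancels the tail $|y|^{4-n}$ of $\Lambda W$, so that $\Theta\in S^{2-n}$. For $n\ge9$, we have $\Theta\in S^{4-n}$ and $\langle\Theta,\Lambda W\rangle=0$. In both cases $\Theta,\Lambda_2\Theta\in L^2$. The resulting law $b\approx c\lambda^\nu$, together with $-\lambda\lambda_t\approx b$, predicts the exponents in Theorem 1.2.

The remainder will have size $b^\alpha$, and $J$ corrections will be used, where
$$J=\Big\lfloor\frac{n-4}{16}\Big\rfloor,\qquad\alpha=\begin{cases}\frac n4+\frac1{20},&n\le7,\\2J+2,&n\ge8.\end{cases}$$
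These numbers satisfy
$$1<\alpha\le2J+2,\qquad\nu\alpha\le\tfrac{39}{20},\qquad\alpha\min\{1,p-1\}>1. \tag{2.3}$$

## 3. The spectral theory of the linearized operator

We now study the operator
$$L=\Delta^2-V,\qquad V=f'(W)\in S^{-8},$$
which is self-adjoint on radial $L^2$ with domain $H^4$. On $\dot H^2$, the pairing $\langle L\cdot,\cdot\rangle$ denotes its quadratic form. We record that
$$V_1:=f''(W)\Lambda W=4V+y\cdot\nabla V,\qquad[L,\Lambda_1]=4L+V_1,\qquad\int V\Lambda W=-\tfrac{n-4}2\int W^p\ne0. \tag{3.1}$$

We use the following known result [13, 3]. The first two eigenvalues of the problem $\Delta^2\phi=\mu W^{p-1}\phi$ in $\dot H^2(\mathbb R^n)$ are $\mu=1$, which is simple, and $\mu=p$, whose eigenspace is spanned by $\Lambda W$ and the $\partial_iW$.

Hence $L$ has exactly one negative eigenvalue, $LY=-\omega^2Y$ with $\|Y\|=1$ and $\omega>0$. Its radial kernel in $\dot H^2$ is spanned by $\Lambda W$, which belongs to $L^2$ exactly when $n\ge9$.

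**Proposition 3.1.** *The eigenfunctions of $L$ with nonzero eigenvalue are Schwartz functions. The positive eigenvalues, counted with multiplicity, are finite in number.*

*Proof.* Let $L\phi=e\phi$ with $e\ne0$. Then $\phi\in H^k$ for all $k$, and
$$(|\xi|^4-e)\hat\phi=\widehat{V\phi}.$$
If $\hat\phi\in H^k$, the right side is in $H^{k+8}$. When $e>0$, it vanishes on $|\xi|^4=e$, because it is radial and $\hat\phi\in L^2$. The division then costs one derivative, as in Agmon's argument [1]. Thus $\hat\phi\in H^{k+7}$, and iteration proves the first claim.

Suppose that $\phi_j$ is an infinite orthogonal sequence of eigenfunctions, with eigenvalues $e_j>0$ and $\|\Delta\phi_j\|=1$. The identity $\langle[L,\Lambda_1]\phi_j,\phi_j\rangle=0$ reads
$$\langle(y\cdot\nabla V)\phi_j,\phi_j\rangle=-4 .$$
This form is compact on $\dot H^2$, so a subsequence has a nonzero weak limit $\phi$.

Since $e_j\|\phi_j\|^2\le1$, we must have $e_j\to0$. Otherwise a subsequence would be bounded and orthogonal in $L^2$, forcing $\phi=0$. Therefore $\phi=c\Lambda W$ with $c\neq0$.

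If $n\le11$, then $V\in L^{2n/(n+4)}$. Passing to the limit in $\widehat{V\phi_j}(\xi_j)=0$, where $|\xi_j|^4=e_j$, gives $\int V\Lambda W=0$. This contradicts (3.1).

If $n\ge12$, set $h_j=\widehat{V\phi_j}$. By Hardy's inequality for $\phi_j$, this sequence is bounded in $H^3$. On the shell $\frac12\le|\xi|/e_j^{1/4}\le2$, use the one-dimensional Hardy inequality at the zero of $h_j$. Elsewhere, use $||\xi|^4-e_j|\gtrsim|\xi|^4$. This yields
$$\big\||\xi|\hat\phi_j\big\|\lesssim\big\||\xi|^{-3}h_j\big\|+\big\||\xi|^{-2}\nabla h_j\big\|\lesssim\|h_j\|_{H^3}.$$
So $\phi_j$ is bounded in $L^{2n/(n-2)}$. As $\Lambda W\in L^{2n/(n+2)}$, the relation $\langle\phi_j,\Lambda W\rangle=0$ passes to the limit and gives $c=0$, a contradiction. ∎

**Notation 3.2.** Let $\phi_1,\dots,\phi_\ell$, with $\ell\ge0$, be an orthonormal basis of eigenfunctions for the positive eigenvalues $e_1,\dots,e_\ell$. Let $\Pi$, $\Pi_0$ and $\Pi_c$ be the projections onto their span, onto the $L^2$ kernel, and onto the continuous subspace. For $h$ in $L^2$ or $\dot H^2$, put
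$$h^\perp=h-\langle h,Y\rangle Y-\Pi h.$$
By linear independence, we can fix $Z\in C_c^\infty$ with
$$\langle Z,\Lambda W\rangle=1,\qquad\langle Z,Y\rangle=\langle Z,\phi_j\rangle=0 .$$

We then have the coercivity estimate
$$\langle Lh,h\rangle\ge c\|\Delta h\|^2-C\langle h,Y\rangle^2\qquad\text{for }h\in\dot H^2,\ \langle h,Z\rangle=0. \tag{3.2}$$
Indeed, the form is nonnegative on $Y^\perp$ and is a compact perturbation of $\|\Delta h\|^2$. If (3.2) failed, there would be a nonzero element of the kernel orthogonal to $Z$.

For $g\in\dot H^2$ with $\Delta^2g\in L^2$, define
$$\|g\|_*=\|\Delta^2g\|+\|\langle y\rangle^{-5}g\| .$$

**Lemma 3.3.** *For $r\ge1$ one has $|g(r)|\lesssim\|g\|_*r^{4-n/2}\log(2r)$. If $\langle g,Z\rangle=0$, then $\|g\|_*\lesssim\|Lg\|$. Consequently, there is a compact operator $G$ on $L^2$ such that $G(Lg)=V_1g$ for all such $g$.*

*Proof.* We have $r^{n-1}g'(r)=c\int_{|y|<r}\Delta g$ and $\|\Delta g\|_{L^{p+1}}\lesssim\|\Delta^2g\|$. Hence $|g'(r)|\lesssim r^{3-n/2}\|\Delta^2g\|$. Integrate from infinity if $n\ge9$, and from a point of $[1,2]$ if $n\le8$. This gives the pointwise bound.

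Together with interior regularity, this shows that $g\mapsto\langle y\rangle^{-5}g$ maps $\|\cdot\|_*$-bounded sets to precompact subsets of $L^2$.

Suppose that $\|g_j\|_*=1$, $\langle g_j,Z\rangle=0$ and $\|Lg_j\|\to0$. A subsequence converges to some $g\ne0$ with $\Delta^2g=Vg$ and $\Delta g\in L^{p+1}$. Since $Vg\in L^{2n/(n+4)}$, the function $h=\Delta^{-2}(Vg)$ lies in $\dot H^2$. By Liouville's theorem, $g-h$ is harmonic. Being radial, it equals a constant $c$.

If $n\ge9$, decay gives $c=0$. If $n\le8$, pair the equation $Lh=cV$ with $\Lambda W$ and use (3.1) to get $c=0$ again. Thus $g\in\dot H^2$ is in the kernel and orthogonal to $Z$, so $g=0$, a contradiction.

Finally, extend $Lg\mapsto V_1g$ by continuity, and by zero on the orthogonal complement of its domain. ∎

The following proposition is our substitute for local energy decay.

**Proposition 3.4.** *Fix $\psi\in C_c^\infty$. Consider the weakly continuous solutions on $[0,S]$ of*
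$$w_s=z-\langle z,Z\rangle\Lambda W,\qquad z_s=-Lw,\qquad\langle w,Z\rangle=0, \tag{3.3}$$
*with $\|\Delta w\|+\|z\|\le1$. Uniformly over these solutions,*
$$\frac1S\int_0^S\langle w^\perp,\psi\rangle^2+\langle\Pi_cz,\psi\rangle^2\,ds\to0\qquad\text{as }S\to\infty.$$

*Proof.* For $w\in H^2$, put $Aw=\sqrt L\,\Pi_cw$. Since $\|Aw\|^2=\langle Lw^\perp,w^\perp\rangle$, this map extends to $\dot H^2$, and $A\Lambda W=0$.

If $\langle w,Z\rangle=0$, then $\|\Delta w^\perp\|\lesssim\|Aw\|$ by (3.2). Hence $\langle w^\perp,\psi\rangle=\langle Aw,\tilde\psi\rangle$ for a fixed $\tilde\psi\in\operatorname{ran}\Pi_c$.

Test (3.3) against vectors in $\operatorname{ran}\Pi_c$ with compact spectral support in $(0,\infty)$. We find that $\Xi=\Pi_cz+iAw$ solves $\Xi_s=i\sqrt L\,\Xi$, so $\Xi(s)=e^{is\sqrt L}\Xi(0)$.

For $\varphi\in\operatorname{ran}\Pi_c$, we bound an operator norm by the Hilbert–Schmidt norm:
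$$\frac1S\int_0^S|\langle\Xi(s),\varphi\rangle|^2ds\le\|\Xi(0)\|^2\Big(\frac1{S^2}\iint_{[0,S]^2}\big|\langle e^{i(s-s')\sqrt L}\varphi,\varphi\rangle\big|^2ds\,ds'\Big)^{1/2}.$$
The spectral measure of $\varphi$ has no atoms, so the last factor tends to zero by Wiener's theorem. This is the RAGE argument [17]. Apply it with $\varphi=\tilde\psi$ and $\varphi=\Pi_c\psi$. ∎

## 4. Renormalization Step: The approximate solution

For $n\le19$ we have $J=0$, and the choice $P_0=W$ is accurate enough. In higher dimensions, the small power $p-1$ forces us to reduce the error further. We do this by solving $J$ elliptic equations.

**Lemma 4.1.** *Let $\frac{n+4}2<k<n$, and let $F\in S^{-k}$ satisfy $\langle F,\Lambda W\rangle=0$. There is $T\in S^{4-k}$ with $LT=F$ and $\langle T,Z\rangle=0$.*

*Proof.* Since $F\in L^{2n/(n+4)}$, the Fredholm alternative gives a solution $T\in\dot H^2$. We normalize it by adding a multiple of $\Lambda W$. It is smooth, satisfies $|T|\lesssim\langle y\rangle^{-(n-4)/2}$ by radiality, and solves $T=\Delta^{-2}(F+VT)$.

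Apply twice the formula
$$(-\Delta)^{-1}h(r)=\int_r^\infty\varrho^{1-n}\int_0^\varrho h(t)t^{n-1}\,dt\,d\varrho .$$
It shows that $\Delta^{-2}$ gains four symbol derivatives and loses four powers of decay, for decay exponents in $(4,n)$. As $V\in S^{-8}$, iteration gives $T\in S^{4-k}$. ∎

**Proposition 4.2.** *For small $b>0$, there are $P_0(b)$ and $\gamma(b)=-\nu b^2+O(b^4)$ such that*
$$\langle P_0-W,Z\rangle=0,\qquad\|R\|\lesssim b^\alpha,\qquad\|D_2R\|\lesssim b^{\alpha+1}.$$

1. *If $n\le19$, then $\gamma=-\nu b^2$, $P_0=W$, $P_1=b\Lambda W$ and $P_2=R=b^2\Theta$.*

2. *If $n\ge20$, the functions*
$$b^{-2}(P_0-W),\qquad b^{-3}(P_1-b\Lambda W),\qquad b^{-4}(P_2-b^2\Theta)$$
*and their images under $b\partial_b$ are bounded in $S^{8-n}$. The first two are supported in $|y|\le2b^{-1/3}$.*

*Proof.* The first case was computed in Section 2. Let $n\ge20$, and set
$$Q=W+\sum_{j=1}^Jb^{2j}T_j,\qquad\gamma=\sum_{j=1}^J\gamma_jb^{2j}.$$
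We choose $T_j\in S^{4-n+4j}$ and $\gamma_j$ by induction. In the Taylor expansion of $D_1D_0Q+\Delta^2Q-f(Q)$ in $b$, only even powers occur. The coefficient of $b^{2j}$ is
$$LT_j+\gamma_j\Lambda W+F_j,$$
where $F_j$ depends only on earlier choices.

The contribution of $D_1D_0Q$ to $F_j$ lies in $S^{4j-n}$. The nonlinear contributions are multiples of $W^p\prod(T_i/W)$, with indices summing to $j$, and lie in $S^{4j-n-4}$. Thus $F_j\in S^{4j-n}$.

Choose $\gamma_j$ so that $\gamma_j\Lambda W+F_j$ is orthogonal to $\Lambda W$. Since $4J\le(n-4)/4$, Lemma 4.1 applies with $k=n-4j$ and provides $T_j$. As $F_1=\Lambda_1\Lambda W$, we have $\gamma_1=0$.

Now define
$$P_0=W+\chi(b^{1/3}y)(Q-W).$$
On the support of the cutoff, $b^2\langle y\rangle^4\lesssim b^{2/3}$. This gives the symbol bounds, and it shows that $P_0\ge W/2$. We may therefore apply Taylor's formula to $f$, obtaining
$$|R|+|b\partial_bR|+|y\cdot\nabla R|\lesssim\begin{cases}b^{2J+2}\langle y\rangle^{4-n+4J},&|y|\le b^{-1/3},\\ b^2\langle y\rangle^{4-n},&|y|\ge b^{-1/3}.\end{cases}$$
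The two $L^2$ norms are $O(b^{2J+2})$ and $O(b^{2+(n-8)/6})$. For $n\ge20$ we have $(n-8)/6\ge(n-4)/8\ge2J$, which concludes the proof. ∎

In all dimensions, it follows that
$$|P_0-W|+b^{-1}|P_1-b\Lambda W|\lesssim b^{2/3}W,\qquad|f'(P_0)-V|\lesssim b^2\langle y\rangle^{-4}. \tag{4.1}$$

## 5. The equations for the remainder

We now compare an exact $H^4\times H^2$ solution with the approximate one. The goal of this section is to isolate the terms that matter in the energy estimate, and to justify the law for $b$.

Suppose that $(u,u_t)$ is close in $\dot H^2\times L^2$ to some $(W_\mu,0)$. The implicit function theorem determines $\lambda$ and then $b$ from
$$\langle U_0-W,Z\rangle=0,\qquad\langle U_1,Z\rangle=\langle P_1(b),Z\rangle .$$
For small $b$, the last expression is a polynomial of the form $b+O(b^3)$. Both parameters are continuous functions of $(u,u_t)$, are $C^1$ in time, and $|b|\lesssim\|u_t\|$. When $b>0$, put
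$$g=U_0-P_0,\qquad w=U_1-P_1,\qquad z=U_2-P_2,\qquad\theta=b^\alpha.$$
Then $\langle g,Z\rangle=\langle w,Z\rangle=0$.

Introduce the coordinates
$$a_\pm=\langle z,Y\rangle\pm\omega\langle w,Y\rangle,\qquad w_j=\langle w,\phi_j\rangle,\qquad z_j=\langle z,\phi_j\rangle,$$
and the energies
$$E_c=\langle Lw^\perp,w^\perp\rangle+\|z^\perp\|^2,\qquad E_p=\sum_j(e_jw_j^2+z_j^2).$$
The stable and unstable parts of the remainder are measured by
$$E_{\rm st}=E_c+a_-^2,\qquad\mathbf a=\big(a_+,(\sqrt{e_j}\,w_j,z_j)_j\big)\in\mathbb R^{2\ell+1}.$$
By (3.2), $N:=(E_{\rm st}+|\mathbf a|^2)^{1/2}\asymp\|\Delta w\|+\|z\|$.

**Definition 5.1.** Let $M$ be large and $\varepsilon$ be small depending on $M$. A solution is *trapped* on an interval if, throughout it,
$$\|\Delta(U_0-W)\|+\|U_1\|\le\varepsilon,\qquad\|u\|\le\varepsilon^2,\qquad b>0,\qquad\lambda^2\le\theta,\qquad N\le5M\theta.$$

From now on, implicit constants are independent of $M$ and $\varepsilon$ unless indicated by a subscript. The symbol $o(1)$ denotes a quantity that tends to zero as $\varepsilon\to0$ with $M$ fixed, uniformly over trapped solutions. In particular, $b=o(1)$ and $M\theta=o(b)$. We let $\tau>0$ be a sufficiently small constant depending only on $n$. Set
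$$\rho=\frac n2\quad(n\le12),\qquad\rho=\frac{n(n-4)}{4(n-8)}\quad(n\ge12),$$
so that $n/4<\rho\le n/2$.

**Lemma 5.2.** *Assume the first three conditions of Definition 5.1, and let $\mathcal N=f(U_0)-f(P_0)-Vg$. Then*
$$\|\mathcal N\|+\big\|b^{-1}\big(f'(U_0)-f'(P_0)\big)P_1-V_1g\big\|\le o(1)\|g\|_*,\tag{5.1}$$
$$\sup_{0\le\kappa\le1}\|f'(P_0+\kappa g)-V\|_{L^\rho}\lesssim b^2+\|g\|_*^{\min\{1,p-1\}}. \tag{5.2}$$

*Proof.* Fix $\epsilon'>0$. By homogeneity and (4.1), both functions in (5.1) are bounded pointwise by $\epsilon'V|g|+C_{\epsilon'}|g|^p$ once $b$ is small. To see this, use the smoothness of $f$ near $1$ when $|g|/W$ is small, and its growth otherwise. The Gagliardo–Nirenberg inequality
$$\big\||g|^p\big\|\lesssim\|\Delta g\|^{p-1}\|\Delta^2g\| \tag{5.3}$$
and $\|\Delta g\|\lesssim\varepsilon$ now give (5.1).

By (4.1), $\|f'(P_0)-V\|_{L^\rho}\lesssim b^2$. If $n\ge12$, then $f'$ is Hölder continuous of order $p-1$, and $\rho(p-1)=2n/(n-8)$. So (5.2) follows from Sobolev's inequality.

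If $n\le11$, then $P_0=W$, and the function in (5.2) is $O(W^{p-2}|g|+|g|^{p-1})$. Here $W^{p-2}\asymp\langle y\rangle^{n-12}$. Lemma 3.3 and the local embedding $H^4\subset L^{n/2}$ give $\|W^{p-2}g\|_{L^{n/2}}\lesssim\|g\|_*$. Finally, Gagliardo–Nirenberg gives $\||g|^{p-1}\|_{L^{n/2}}\lesssim\|\Delta g\|^{p-2}\|\Delta^2g\|$. ∎

**Proposition 5.3.** *Let $\delta_1=\beta-b$, $\delta_2=b_s-\gamma(b)$ and $q=f'(U_0)-V$. A trapped solution satisfies*
$$\|g\|_*\lesssim M\theta,\qquad\|\Pi_0z\|\lesssim\theta,\qquad|\delta_1|+|\delta_2-\langle z,Z\rangle|\lesssim Mb\theta,\qquad\|q\|_{L^\rho}\lesssim_Mb^{1+\tau}.$$
*Moreover,*
$$\begin{aligned}w_s+\beta\Lambda_1w&=z-\delta_2\Lambda W+F_1,\\ z_s+\beta\Lambda_2z&=-Lw+qw+\beta Bz+F_2,\end{aligned}\tag{5.4}$$
*where $\|\Delta F_1\|+\|F_2\|\lesssim b\theta$, and $B$ is the compact operator*
$$Bz=-Gz-2\langle z,Z\rangle\Theta .$$

*Proof.* The equation for $U_2$ in (2.1) reads
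$$Lg=-z+\mathcal N-R-m\lambda^4U_0. \tag{5.5}$$
We have $\|R\|+\lambda^4\|U_0\|\lesssim\theta$. Lemma 3.3 and (5.1) give $\|g\|_*\lesssim M\theta$, and hence $\|Lg+z\|\lesssim\theta$.

Applying $\Pi_0$ and $G$ to $Lg+z$, we obtain
$$\|\Pi_0z\|\lesssim\theta,\qquad\|V_1g+Gz\|\lesssim\theta .$$
The bound on $q$ follows from (5.2) and (2.3).

The other equations in (2.1), together with (2.2), give
$$\begin{aligned}g_s+\beta\Lambda_0g&=w-\delta_1\Lambda_0P_0-\delta_2\partial_bP_0,\\ w_s+\beta\Lambda_1w&=z-\delta_1\Lambda_1P_1-\delta_2\partial_bP_1,\\ z_s+\beta\Lambda_2z&=-Lw+qw+\big(f'(U_0)-f'(P_0)\big)P_1-\delta_1\Lambda_2P_2-\delta_2\partial_bP_2-D_2R-m\lambda^4U_1.\end{aligned}\tag{5.6}$$
Pair the first line with $Z$. Since $\langle\partial_bP_0,Z\rangle=0$ and $\langle\Lambda_0P_0,Z\rangle=1+O(b^2)$, we get $|\delta_1|\lesssim|\beta|\,\|g\|_*$. Thus $|\delta_1|\lesssim Mb\theta$. Pairing the second line with $Z$ gives the estimate on $\delta_2$.

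By Proposition 4.2, $\partial_bP_1=\Lambda W+O(b^2)$ in $\dot H^2$, and $\partial_bP_2=2b\Theta+O(b^3)$ in $L^2$. By (5.1),
$$\big(f'(U_0)-f'(P_0)\big)P_1=-bGz+O(b\theta)\quad\text{in }L^2.$$
Lastly, $\|D_2R\|+\lambda^4\|U_1\|\lesssim b\theta$. All other errors are $o(b\theta)$, and (5.4) follows. ∎

In particular, $\beta=(1+o(1))b>0$. We may therefore use
$$\sigma=\log\frac{\lambda(0)}{\lambda(t)},\qquad d\sigma=\beta\,ds,$$
as a time variable. The bound $|\delta_2|\lesssim M\theta$ is too weak in low dimensions. We improve it by testing against a truncation of $\Lambda W$, as in [16, 6].

**Proposition 5.4.** *Suppose the solution is trapped on $[\sigma_1,\sigma_2]$, where $\sigma_2\le\sigma_1+1$. With $b_1=b(\sigma_1)$, one has on this interval*
$$\Big|e^{\nu(\sigma-\sigma_1)}\frac{b(\sigma)}{b_1}-1\Big|\lesssim_M\begin{cases}b_1^\tau,&n\ne8,\\|\log b_1|^{-1/2},&n=8.\end{cases}$$

*Proof.* By a continuity argument, we may assume that $b/b_1\in[1/10,10]$. The interval then has $s$-length $O(1/b_1)$. If $n\ge20$, then $|b_s|\lesssim Mb^4$, which suffices.

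Let $n\le19$. Put
$$r_1=b_1^{-1/2},\qquad\psi=\chi(y/r_1)\Lambda W,\qquad\mu=\langle\Lambda W,\psi\rangle .$$
Then $\mu\asymp r_1^{8-n}$ for $n\le7$, $\mu\asymp\log r_1$ for $n=8$, and $\mu\asymp1$ for $n\ge9$. Also $\|\psi\|+\|\Lambda_1\psi\|\lesssim\mu^{1/2}$.

The second line of (5.6) gives
$$\mu\delta_2=-\partial_s\langle w,\psi\rangle+\beta\langle w,\Lambda_1\psi\rangle+\langle z,\psi\rangle+O(\mu b|\delta_1|).$$
On the other hand, $\partial_s(e^{\nu\sigma}b)=e^{\nu\sigma}(\delta_2+\nu b\delta_1)$. After integrating by parts in $s$, the quantity to be estimated is at most a constant times
$$\frac{\sup\big(|\langle w,\psi\rangle|+|\langle w,\Lambda_1\psi\rangle|\big)}{\mu b_1}+\frac{\sup|\langle z,\psi\rangle|}{\mu b_1^2}+Mb_1^\alpha. \tag{5.7}$$

If $n\le8$, Hardy's inequality $\||y|^{-2}w\|\lesssim\|\Delta w\|$ bounds (5.7) by $CMb_1^{\alpha-2}\mu^{-1/2}$. This is $O(Mb_1^{1/20})$ for $n\le7$, and $O(M|\log b_1|^{-1/2})$ for $n=8$.

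If $9\le n\le19$, then $\alpha=2$ and $\||y|^2\psi\|+\||y|^2\Lambda_1\psi\|\lesssim r_1^{3/2}$. So the first term of (5.7) is $O(Mb_1^{1/4})$.

For the second term, pair (5.5) with $\psi$. Both $Lg$ and $R$ are orthogonal to $\Lambda W$, and $\|\psi-\Lambda W\|\lesssim b_1^{1/4}$. Their contribution is therefore $O(Mb_1^{9/4})$. The mass term contributes $O(\lambda^4r_1^2)=O(b_1^3)$.

Finally, write $\mathcal N=\bar qg$, where $\|\bar q\|_{L^\rho}\lesssim_Mb^{1+\tau}$ by (5.2). Define $k$ by $\frac1k=\frac12+\frac4n-\frac1\rho$, so that $\frac1k\in(\frac12,\frac12+\frac2n]$. Then $\|\psi\|_{L^k}\lesssim r_1^2$, and
$$|\langle\mathcal N,\psi\rangle|\le\|\bar q\|_{L^\rho}\|g\|_{L^{2n/(n-8)}}\|\psi\|_{L^k}\lesssim_Mb_1^{2+\tau}.\qquad∎$$

## 6. Energy estimates by means of time averages

The terms of (5.4) that carry a factor $\beta$ are not small when integrated over a unit interval in $\sigma$. In this section, we show that after averaging they leave only a damping of the stable part and a growth of the unstable part.

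Throughout, the solution is trapped on $[\sigma_1,\sigma_2]$ with $\sigma_2\le\sigma_1+1$. We write $b_1$ and $\theta_1$ for the values at $\sigma_1$. By Proposition 5.4, $b\asymp b_1$ and $\theta\asymp\theta_1$, and the interval has $s$-length $O(1/b_1)$.

**Theorem 6.1.** *With $C$ independent of $M$,*
$$\begin{aligned}E_{\rm st}(\sigma_2)&\le e^{-4(\sigma_2-\sigma_1)}E_{\rm st}(\sigma_1)+CM\theta_1^2,\\ |\mathbf a(\sigma_2)|^2&\ge e^{2(\sigma_2-\sigma_1)}|\mathbf a(\sigma_1)|^2-CM\theta_1^2.\end{aligned}$$

We begin with two lemmas.

**Lemma 6.2.** *The energy $\mathcal E=\langle Lw,w\rangle+\|z\|^2=E_c+E_p+a_+a_-$ satisfies*
$$[\mathcal E]_{\sigma_1}^{\sigma_2}=\int_{\sigma_1}^{\sigma_2}\big(-4\mathcal E-\langle V_1w,w\rangle+2\langle Bz,z\rangle\big)\,d\sigma+O(M\theta_1^2).$$

*Proof.* Work on an $s$-interval of length at most one, rescaled so that $\lambda=1$ at its start. Return to the variables $(t,x)$ by setting
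$$\tilde w=\lambda^{-n/2}w(\cdot/\lambda),\qquad\tilde z=\lambda^{-n/2-2}z(\cdot/\lambda).$$
This removes the terms $\beta\Lambda_1w$ and $\beta\Lambda_2z$ from (5.4).

The function $\Psi=\tilde z+i\Delta\tilde w$ then solves a Schrödinger equation. Its forcing consists of the rescaled $qw$, and of terms that are $O(M\theta_1)$ in $L^\infty L^2$. Its Strichartz norm is finite by Proposition A.2, and is $O(M\theta_1)$ by (A.1) and Lemma A.1, because $\|q\|_{L^\rho}$ is small. Consequently
$$\int|\langle qw,z\rangle|\,ds\lesssim_Mb_1^{1+\tau}\theta_1^2$$
on this interval. The sum over $O(1/b_1)$ such intervals is $o(\theta_1^2)$.

Next, use the $L^2$ identity for $\Psi$ in
$$\mathcal E=\lambda^4\big(\|\Psi\|^2-\langle\lambda^{-4}V(\cdot/\lambda)\tilde w,\tilde w\rangle\big).$$
Together with (3.1) and $L\Lambda W=0$, this gives, in integrated form,
$$\mathcal E_s=\beta\big(-4\mathcal E-\langle V_1w,w\rangle+2\langle Bz,z\rangle\big)+2\langle Lw,F_1\rangle+2\langle z,F_2+qw\rangle.$$
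The terms with $F_1$ and $F_2$ are $O(Mb_1\theta_1^2)$, and so integrate to $O(M\theta_1^2)$. ∎

**Lemma 6.3.** *If $K_1:\dot H^2\to L^2$ and $K_2:L^2\to L^2$ are fixed compact operators, then*
$$\int_{\sigma_1}^{\sigma_2}\big(\|K_1w^\perp\|^2+\|K_2\Pi_cz\|^2\big)\,d\sigma=o(\theta_1^2).$$

*Proof.* By finite-rank approximation and density, it suffices to treat the integrand $\langle w^\perp,\psi\rangle^2+\langle\Pi_cz,\psi\rangle^2$ for a fixed $\psi\in C_c^\infty$.

Fix $S$. Consider any sequence of trapped solutions with $\varepsilon\to0$, and for each of them an $s$-interval of length $S$ inside $[\sigma_1,\sigma_2]$. After translation in $s$, the pairs $(w,z)/(M\theta_1)$ are bounded in $\dot H^2\times L^2$. By (5.4), they are equicontinuous with values in distributions. A subsequence therefore converges weakly, uniformly in $s$. By Proposition 5.3, the limit solves (3.3).

Proposition 3.4 now shows that, for $\varepsilon$ small depending on $S$, the average of the integrand over every such interval is at most $c(S)M^2\theta_1^2$, where $c(S)\to0$ as $S\to\infty$.

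Divide $[\sigma_1,\sigma_2]$ into intervals of $s$-length $S$ and one shorter interval. Since $d\sigma\asymp b_1ds$, the integral is $O\big((c(S)+Sb_1)M^2\theta_1^2\big)$. Let $\varepsilon\to0$, and then $S\to\infty$. ∎

*Proof of Theorem 6.1.*

**The modes $a_\pm$.** The function $\Lambda W$ is orthogonal to $Y$ and to each $\phi_j$. Pairing (5.4) with these functions gives
$$(a_\pm)_s=\pm\omega a_\pm+O(Mb_1\theta_1),$$
$$(w_j)_s=z_j+O(Mb_1\theta_1),\qquad(z_j)_s=-e_jw_j+O(Mb_1\theta_1). \tag{6.1}$$
Hence $\pm(a_\pm^2)_s\ge\omega a_\pm^2-CM^2b_1^2\theta_1^2$. Since $4\beta\le\omega$, the two inequalities of the theorem hold for $a_-^2$ and $a_+^2$ respectively.

Integration also gives $\int a_\pm^2\,ds\lesssim M^2\theta_1^2$. Using $|(a_+a_-)_s|\lesssim Mb_1\theta_1(|a_+|+|a_-|)$, we deduce
$$\int_{\sigma_1}^{\sigma_2}a_\pm^2\,d\sigma=o(\theta_1^2),\qquad[a_+a_-]_{\sigma_1}^{\sigma_2}=o(\theta_1^2). \tag{6.2}$$

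**Reduction to the positive eigenvalues.** Decompose
$$w=\langle w,Y\rangle Y+\Pi w+w^\perp,\qquad z=\langle z,Y\rangle Y+\Pi z+\Pi_0z+\Pi_cz .$$
We use (6.2), Lemma 6.3 and $\|\Pi_0z\|\lesssim\theta_1$. They show that, in the $\sigma$-integral of any fixed compact quadratic form, $(w,z)$ may be replaced by $(\Pi w,\Pi z)$ with an error $O(M\theta_1^2)$.

Since $\langle\phi_j,Z\rangle=0$, we have $B\phi_j=-V_1\phi_j/e_j$. Put $v_{ij}=\langle V_1\phi_i,\phi_j\rangle$ and
$$\mathcal Q=-\sum_{i,j}v_{ij}\big(w_iw_j+2e_i^{-1}z_iz_j\big).$$
Lemma 6.2 becomes
$$[\mathcal E]_{\sigma_1}^{\sigma_2}=\int_{\sigma_1}^{\sigma_2}(-4\mathcal E+\mathcal Q)\,d\sigma+O(M\theta_1^2). \tag{6.3}$$

Similarly, (5.4) gives
$$(E_p)_s=2\beta\big(-\langle L\Pi w,\Lambda_1w\rangle-\langle\Pi z,\Lambda_2z\rangle+\langle\Pi z,Bz\rangle\big)+O(Mb_1\theta_1^2).$$
This form has finite rank, so the same replacement is allowed. By (3.1),
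$$2\langle L\Pi w,\Lambda_1\Pi w\rangle=\langle(4L+V_1)\Pi w,\Pi w\rangle,\qquad\langle\Pi z,\Lambda_2\Pi z\rangle=2\|\Pi z\|^2 .$$
We obtain
$$[E_p]_{\sigma_1}^{\sigma_2}=\int_{\sigma_1}^{\sigma_2}(-4E_p+\mathcal Q)\,d\sigma+O(M\theta_1^2). \tag{6.4}$$
Subtracting (6.4) from (6.3) and using (6.2),
$$[E_c]_{\sigma_1}^{\sigma_2}=-4\int_{\sigma_1}^{\sigma_2}E_c\,d\sigma+O(M\theta_1^2). \tag{6.5}$$

**The average of $\mathcal Q$.** Write $X\equiv X'$ if $\int_{\sigma_1}^{\sigma_2}(X-X')\,d\sigma=o(\theta_1^2)$. Differentiate $b\,w_iz_j$ using (6.1), and recall that $|b_s|+|\delta_1|=o(b)$. This gives
$$z_iz_j\equiv e_jw_iw_j .$$
Exchanging $i$ and $j$ shows that $w_iw_j\equiv z_iz_j\equiv0$ when $e_i\ne e_j$.

When $e_i=e_j$, we have $\langle[L,\Lambda_1]\phi_i,\phi_j\rangle=0$, so (3.1) gives $v_{ij}=-4e_i\delta_{ij}$. Therefore
$$\mathcal Q\equiv12\sum_je_jw_j^2\equiv6E_p,$$
and (6.4) becomes
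$$[E_p]_{\sigma_1}^{\sigma_2}=2\int_{\sigma_1}^{\sigma_2}E_p\,d\sigma+O(M\theta_1^2). \tag{6.6}$$
Both (6.5) and (6.6) hold with $\sigma_2$ replaced by any intermediate time. Grönwall's lemma and the estimates for $a_\pm$ finish the proof. ∎

## 7. End of the proof

We first define a family of initial data and show that its solutions can leave the trapped regime only through $\mathbf a$. A degree argument then yields a solution that never leaves, whose asymptotics we compute. The parameters are chosen in this order: $M$ large, then $\varepsilon$, $b_0$ and $\lambda_0$ small. Put $\theta_0=b_0^\alpha$.

**Step 1: The initial data.** For $\zeta\in\mathbb R^{2\ell+1}$ with $|\zeta|\le2M$, let $w_\zeta,z_\zeta\in\operatorname{span}\{Y,\phi_j\}$ have coordinates $a_-=0$ and $\mathbf a=\theta_0\zeta$. Let $g_\zeta=-L^{-1}z_\zeta$, taken in the same span. At scale $\lambda_0$, prescribe
$$U_0=\chi(b_0^{3/5}y)\big(P_0(b_0)+g_\zeta\big),\qquad U_1=\chi(b_0^{3/5}y)\big(P_1(b_0)+w_\zeta\big).$$
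These data are smooth, compactly supported and affine in $\zeta$. Their modulation parameters are $\lambda_0$ and $b_0$.

The cutoff affects only the tails of $W$, of $b_0\Lambda W$, and of Schwartz functions. Thus
$$\|g-g_\zeta\|_*+\|\Delta(w-w_\zeta)\|\lesssim b_0^{3n/10}+b_0^{1+3(n-4)/10}+o(\theta_0)\lesssim\theta_0,$$
$$\|\Delta(U_0-W)\|+\|U_1\|\lesssim b_0^{1/10}.$$
By (5.5) and (5.1), $\|z-z_\zeta\|\lesssim\theta_0$ once $\lambda_0$ is small.

Let $E_W=\frac12\|\Delta W\|^2-\frac1{p+1}\int W^{p+1}$. At time zero, we obtain
$$E_{\rm st}\le C\theta^2,\qquad|\mathbf a/\theta-\zeta|\le C,\qquad E-E_W<\varepsilon^3, \tag{7.1}$$
with $C$ independent of $M$. Moreover, $\|u(0)\|$ and $\lambda_0^2/\theta_0$ can be made as small as we wish.

By continuity, these properties persist, with a larger $C$, if one fixed small element of $H^4\times H^2$ is added to the whole family. We allow such a perturbation in what follows. This provides the open set $\mathcal O$, while $\mathcal X$ is the span of the $\zeta$-directions. The zero perturbation gives data in $C_c^\infty\times C_c^\infty$.

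**Step 2: Improvement of the trapping conditions.** Suppose that the solution is trapped on $[0,t]$, with $|\mathbf a|\le4M\theta$ there.

Let $h=U_0-W$. Since $\langle h,Y\rangle=O(b^2+M\theta)=o(\varepsilon)$, energy conservation and (3.2) give
$$\|\Delta h\|^2+\|U_1\|^2\lesssim\varepsilon^3+o(\varepsilon^2).$$
This improves the first condition of Definition 5.1.

Iterating Proposition 5.4 gives $b\gtrsim b_0e^{-(\nu+o(1))\sigma}$. As $\nu\alpha<2$, the conditions $b>0$ and $\lambda^2\le\theta$ hold strictly. Furthermore,
$$t=\int_0^{\sigma}\frac{\lambda^2}\beta\,d\sigma'\lesssim\frac{\lambda_0^2}{b_0}. \tag{7.2}$$
Hence $\|u(t)\|\le\|u(0)\|+\varepsilon t<\varepsilon^2$.

Set $\mathfrak e=E_{\rm st}/\theta^2$ and $\mathfrak a=|\mathbf a|^2/\theta^2$. For $0\le\sigma_2-\sigma_1\le1$, Theorem 6.1, Proposition 5.4 and (2.3) imply
$$\mathfrak e(\sigma_2)\le e^{-(\sigma_2-\sigma_1)/10}\mathfrak e(\sigma_1)+CM,\qquad\mathfrak a(\sigma_2)\ge e^{2(\sigma_2-\sigma_1)}\mathfrak a(\sigma_1)-CM. \tag{7.3}$$
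Iterating the first inequality gives $\mathfrak e\le C'M\le M^2$ for large $M$. Thus $N\le\sqrt{17}M\theta<5M\theta$.

All the conditions of Definition 5.1 therefore hold strictly. As long as $\sigma$ is bounded, they also bound the $H^4\times H^2$ norm, so the solution continues by Proposition A.2. Two possibilities remain:

- $|\mathbf a|$ reaches $4M\theta$ at a first time $t_2(\zeta)$;
- the solution stays trapped and $\sigma\to\infty$.

**Step 3: The choice of $\zeta$.** Suppose that the first possibility occurs for every $\zeta$. Let
$$t_1(\zeta)=\inf\{t:|\mathbf a(t)|>M\theta(t)\}<t_2(\zeta).$$
If $\mathfrak a(\sigma_1)\ge M^2$, then (7.3) gives $\mathfrak a\ge M^2/2$ on the next unit interval, and $\mathfrak a(\sigma_1+1)\ge M^2$, as long as the solution has not exited. Hence $\mathbf a\ne0$ on $[t_1,t_2]$.

For each $\zeta$, choose a time $t_\zeta<t_2(\zeta)$ at which $|\mathbf a|>M\theta$. By continuous dependence, $t_1(\zeta')\le t_\zeta<t_2(\zeta')$ for all $\zeta'$ near $\zeta$. A partition of unity then gives a continuous function $t_*$ with $t_1\le t_*<t_2$ on the whole ball $|\zeta|\le2M$.

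The map $\zeta\mapsto\mathbf a(t_*(\zeta);\zeta)$ is continuous and never vanishes. On the boundary, $t_1=0$ by (7.1). Decreasing the time to zero therefore deforms the boundary map, without zeros, to $\mathbf a(0;\zeta)$. By (7.1), this last map has degree one, which is a contradiction.

Thus the second possibility occurs for some $\zeta$. By (7.2), $\lambda\to0$ at a finite time $T$. The solution cannot be continued: if $u(t)$ converged in $\dot H^2$, then $U_0$ would tend weakly to zero, whereas it stays close to $W$. For $\varepsilon$ small in terms of $\delta$, this proves part 1 of Theorem 1.2.

**Step 4: The rates.** From now on the solution is fixed, and limits are taken as $t\to T$. Proposition 5.4 gives
$$T-t=\int_\sigma^\infty\frac{\lambda^2}\beta\,d\sigma'\asymp\frac{\lambda(t)^2}{b(t)}. \tag{7.4}$$

Let $n\ge9$. By Proposition 5.4, $b^{-\tau}$ increases by at most a constant on each unit interval in $\sigma$. For $n=8$, the same holds for $|\log b|^{3/2}$. In both cases $|\log b|/\sigma\to0$, so (7.4) gives $|\log(T-t)|/\sigma\to2$. Since also $b\lesssim\varepsilon$, part 3 follows from (7.4).

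Let $n\le7$. Then $b$ decays exponentially in $\sigma$, so the errors in Proposition 5.4 are summable. Hence $b\lambda^{-\nu}$ has a positive limit. Since $-\lambda\lambda_t/b\to1$ and $2-\nu=(n-4)/2$, the derivative of $\lambda^{(n-4)/2}$ has a negative limit. This is the rate in part 2.

**Step 5: Convergence of the remainder for $n\le7$.** The function $\Psi=u_t+i\Delta u$ is bounded in $L^2$, and
$$\Psi_t=i\Delta\Psi+f(u)-mu$$
is bounded in $H^{-2}$. So there is $\Psi^*\in L^2$ with $\|\Psi(t)-\Psi^*\|_{H^{-2}}\lesssim T-t$.

Let $\mathcal P_t$ be the Fourier projection onto $|\xi|^2\le b^{6/5}\lambda^{-2}$. This threshold tends to infinity, because $6\nu/5<2$. By (7.4),
$$\|\mathcal P_t(\Psi-\Psi^*)\|\lesssim b^{1/5}\to0,\qquad\|(1-\mathcal P_t)\Psi^*\|\to0,\qquad\|\mathcal P_t\Delta W_\lambda\|\to0.$$
In rescaled variables, $\Psi-i\Delta W_\lambda$ equals $b\Lambda W+w+i\Delta g$. Since $|\widehat{\Lambda W}(\xi)|\lesssim|\xi|^{-4}$ and $\alpha\ge13/10$,
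$$\|(1-\mathcal P_t)(\Psi-i\Delta W_\lambda)\|\lesssim b^{1-3(8-n)/10}+Mb^{\alpha-6/5}\to0.$$
Thus $u_t+i\Delta\eta\to\Psi^*$ in $L^2$. This completes the proof of Theorem 1.2. ∎

## Appendix A. Some results about the Cauchy problem

For completeness, we give the local theory in $H^4\times H^2$, by the method of Kato [8]. On a time interval $I$, let
$$\mathcal S=L^\infty L^2\cap L^2L^{\frac{2n}{n-2}},\qquad\mathcal S'=L^1L^2+L^2L^{\frac{2n}{n+2}}.$$
The Strichartz estimate of Keel–Tao [9] states that
$$\|\Psi\|_{\mathcal S}\lesssim\|\Psi(0)\|+\|\Psi_t-i\Delta\Psi\|_{\mathcal S'}. \tag{A.1}$$
If $v_{tt}+\Delta^2v=F$, it applies to $\Psi=v_t+i\Delta v$, with forcing $F$.

**Lemma A.1.** *Let $k=n/2$, or let $n\ge7$ and $n/4<k\le n/2$. Then*
$$\|qv\|_{\mathcal S'}\lesssim|I|^{2-\frac n{2k}}\|q\|_{L^\infty L^k}\|\Delta v\|_{\mathcal S}.$$

*Proof.* The inequalities of Hölder and Sobolev give
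$$\|qv\|_{L^1L^2}\lesssim|I|\,\|q\|_{L^\infty L^{n/2}}\|\Delta v\|_{L^\infty L^2},$$
and, for $n\ge7$,
$$\|qv\|_{L^2L^{2n/(n+2)}}\lesssim\|q\|_{L^\infty L^{n/4}}\|\Delta v\|_{L^2L^{2n/(n-2)}}.$$
For intermediate $k$, split $q$ at the height $|I|^{-n/(2k)}\|q\|_{L^\infty L^k}$. ∎

**Proposition A.2.** *Data in $H^4\times H^2$ generate a unique maximal solution $(u,u_t)\in C([0,T);H^4\times H^2)$ of (1.1), with $u_{tt},\Delta u_t\in\mathcal S$ on compact intervals. The energy is conserved. If $T<\infty$, the $H^4\times H^2$ norm is unbounded. On compact subintervals of $[0,T)$, nearby data generate solutions which depend continuously on the data in this norm.*

*Proof.* With $\rho$ as in Section 5, $f'$ maps bounded subsets of $H^4$ to bounded subsets of $L^\rho$. Consider the functions with the given initial data and
$$\|u\|_{L^\infty H^4}+\|u_t\|_{L^\infty H^2}+\|\Delta u_t\|_{\mathcal S}\le A.$$
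They form a complete metric space for the distance $\|\Delta(u-u')\|_{\mathcal S}+\|u-u'\|_{L^\infty L^2}$. Map $u$ to the solution $\bar u$ of
$$\bar u_{tt}+\Delta^2\bar u=f(u)-mu$$
with the same data.

The function $\bar u_t$ solves the linear equation with forcing $f'(u)u_t-mu_t$. So (A.1) and Lemma A.1 control $\bar u_{tt}$ and $\Delta\bar u_t$ in $\mathcal S$. By (5.3),
$$\|u(t)-u(0)\|_{L^{2p}}\lesssim At^{1-1/p},$$
so the equation then controls $\Delta^2\bar u$ in $L^\infty L^2$.

Take $A$ large and $|I|$ small, depending only on the norm of the data. The map then preserves the space, and it is a contraction by Lemma A.1. This gives existence, uniqueness and the continuation criterion. Continuity in $H^4$ follows from the equation, because $u_{tt}$ and $f(u)$ are continuous in $L^2$. This regularity also justifies energy conservation.

If a sequence of data converges in $H^4\times H^2$, the solutions $u_j$ converge in $CH^2$ and are bounded in $H^4$ on a common short interval. By interpolation, $f(u_j)\to f(u)$ in $CL^2$, and $f'(u_j)\to f'(u)$ in $L^\infty L^k$. Here $k=n/2$ if $n\le11$, and $k\in(n/4,\rho)$ otherwise.

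Applying (A.1) and Lemma A.1 to $\partial_t(u_j-u)$ gives convergence of $(\partial_tu_j,\partial_{tt}u_j)$ in $C(H^2\times L^2)$. The equation then gives convergence of $u_j$ in $CH^4$. Finitely many repetitions cover any compact subinterval. ∎

## References

[1] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa 2 (1975).

[2] J. E. Avron and A. Elgart, *Adiabatic theorem without a gap condition*, Comm. Math. Phys. 203 (1999).

[3] T. Bartsch, T. Weth and M. Willem, *A Sobolev inequality with remainder term and critical equations on domains with topology for the polyharmonic operator*, Calc. Var. PDE 18 (2003).

[4] J.-B. Casteras, I. Holopainen and L. Monsaingeon, *Construction of 2-bubbles for the energy critical bi-harmonic Schrödinger equation*, arXiv:2304.14744.

[5] R. Côte, Y. Martel and F. Merle, *Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations*, Rev. Mat. Iberoam. 27 (2011).

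[6] M. Hillairet and P. Raphaël, *Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation*, Anal. PDE 5 (2012).

[7] J. Jendrej, *Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5*, J. Funct. Anal. 272 (2017).

[8] T. Kato, *On nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Phys. Théor. 46 (1987).

[9] M. Keel and T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[10] T. Kim, *Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schrödinger equation*, arXiv:2610.26127.

[11] J. Krieger, W. Schlag and D. Tataru, *Slow blow-up solutions for the $H^1(\mathbb R^3)$ critical focusing semilinear wave equation*, Duke Math. J. 147 (2009).

[12] H. A. Levine, *Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$*, Trans. Amer. Math. Soc. 192 (1974).

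[13] G. Lu and J. Wei, *On a Sobolev inequality with remainder terms*, Proc. Amer. Math. Soc. 128 (2000).

[15] B. Pausader, *Scattering and the Levandosky–Strauss conjecture for fourth-order nonlinear wave equations*, J. Differential Equations 241 (2007).

[16] P. Raphaël and I. Rodnianski, *Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang–Mills problems*, Publ. Math. IHÉS 115 (2012).

[17] M. Reed and B. Simon, *Methods of Modern Mathematical Physics III: Scattering Theory*, Academic Press, 1979.

[18] I. Rodnianski and J. Sterbenz, *On the formation of singularities in the critical $O(3)$ $\sigma$-model*, Ann. of Math. 172 (2010).

[19] D. Samuelian, *Construction of blow-up solutions for the focusing energy-critical nonlinear wave equation in $\mathbb R^4$ and $\mathbb R^5$*, arXiv:2407.08444.
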